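\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\Ex}{\mathop{\bf E\/}\nolimits}
\newcommand{\I}{\mathop{\bf I\/}\nolimits}
\newcommand{\Var}{\mathop{\bf Var\/}\nolimits}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\numberwithin{equation}{section}

\title{Ramsey Numbers of Hypergraph Triangles\\ in Every Uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Three edges of a hypergraph form a triangle if any two of them share a vertex that the third one misses. Ajtai, Koml\'os and Szemer\'edi, and Kim, showed that the triangle-versus-clique Ramsey number of graphs has order $t^2/\log t$. We extend their theorem to every uniformity. If $\mathcal C_3^r$ is the family of $r$-uniform triangles, then for every fixed $r\ge3$,
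\[
R(\mathcal C_3^r,K_t^r)=\Theta\left(\frac{t^{r/(r-1)}}{(\log t)^{1/(r-1)}}\right).
\]
The exponent $r/(r-1)$ remains correct for linear hypergraphs.

We also determine the order of magnitude when only the loose triangle $C_3$ is forbidden, a problem that goes back to Kostochka, Mubayi and Verstra\"ete: for every fixed $r\ge3$,
\[
R(C_3,K_t^r)=\Theta\left(\frac{t^{3/2}}{(\log t)^{1/2}}\right).
\]
As an application, the largest chromatic number of a triangle-free $r$-uniform hypergraph on $n$ vertices has order $(n/\log n)^{1/r}$.
\end{abstract}

\section{Introduction}
An \emph{$r$-graph} is a hypergraph whose edges all have $r$ vertices. It is \emph{linear} if no two edges share two vertices. A vertex set is \emph{independent} if it contains no edge. We write $\alpha(H)$ for the largest size of an independent set in $H$, and $\chi(H)$ for the least number of independent sets that cover its vertices. For an $r$-graph or a family of $r$-graphs $\mathcal F$, the Ramsey number $R(\mathcal F,K_t^r)$ is the least $n$ such that every $\mathcal F$-free $r$-graph on $n$ vertices has an independent set of size $t$.

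For graphs, Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that $R(K_3,K_t)=O(t^2/\log t)$, and Kim \cite{Kim} proved a matching lower bound. Johansson \cite{Joh} found a coloring form of the upper bound: triangle-free graphs of maximum degree $\Delta$ have chromatic number $O(\Delta/\log\Delta)$.

The coloring theorem is now known for hypergraphs. Frieze and Mubayi \cite{FM} treated linear triangle-free $3$-graphs, Cooper and Mubayi \cite{CM} dispensed with linearity, and Li and Postle \cite{LP} handled all uniformities. Kim's theorem has had no such extension. Cooper and Mubayi introduced the Ramsey number $R(\mathcal C_3^r,K_t^r)$ of the family of all $r$-uniform triangles. For $r=3$ they placed it between constant multiples of $t^{3/2}/(\log t)^{3/4}$ and $t^{3/2}/(\log t)^{1/2}$. For general $r$ the deletion method gives the lower bound $t^{1+1/(2r-3)-o(1)}$, and to our knowledge even the correct power of $t$ had not been determined.

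Kostochka, Mubayi and Verstra\"ete \cite{KMV} studied the loose triangle $C_3$ alone. They proved that
\[
\frac{t^{3/2}}{(\log t)^{3/4+o(1)}}\le R(C_3,K_t^r)=O(t^{3/2})
\]
for all $r\ge3$, with no $o(1)$ term when $r=3$, and conjectured that $R(C_3,K_t^r)=o(t^{3/2})$. Basu, Dhawan and Methuku \cite{BDM} recently confirmed this with the bound $O(t^{3/2}/\sqrt{\log\log t})$, and asked for the order of magnitude. For $r=3$, Mattheus, Mubayi, Nie and Verstra\"ete \cite{MMNV} had suggested that it is $t^{3/2}/(\log t)^{3/4}$.

\subsection{Our Results}
We find the order of magnitude of both Ramsey numbers for every $r$. Throughout, $r$ is fixed, implied constants may depend on $r$, and logarithms are natural.

\begin{definition}
Three sets $e,f,g$ form a \emph{triangle} if there are vertices $u\in(e\cap f)\setminus g$, $v\in(f\cap g)\setminus e$ and $w\in(g\cap e)\setminus f$, called its \emph{corners}. The triangle is \emph{loose} if the three pairwise intersections are exactly $\{u\}$, $\{v\}$ and $\{w\}$. The family of $r$-uniform triangles is $\mathcal C_3^r$, and the $r$-uniform loose triangle is $C_3$.
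\end{definition}

\noindent This is equivalent to the definition used in \cite{CM,LP}.

\begin{thm}\label{all}
For every $r\ge3$,
\[
R(\mathcal C_3^r,K_t^r)=\Theta\left(\frac{t^{r/(r-1)}}{(\log t)^{1/(r-1)}}\right).
\]
\end{thm}

\begin{thm}\label{loose}
For every $r\ge3$,
\[
R(C_3,K_t^r)=\Theta\left(\frac{t^{3/2}}{(\log t)^{1/2}}\right).
\]
\end{thm}

Putting $r=2$ in the formula of Theorem \ref{all} gives the result of \cite{AKS,Kim}. Our method also applies to linear hypergraphs, where it gives the exponent but not the order of magnitude. The case $r=3$ of the next theorem is in \cite{KMV}.

\begin{thm}\label{linear}
For every $r\ge3$, the largest number of vertices in a linear triangle-free $r$-graph with no independent set of size $t$ is $t^{r/(r-1)+o(1)}$.
\end{thm}

The upper bound in Theorem \ref{all} follows quickly from \cite{LP}, so the substance of that theorem is a construction. Following \cite{KMV}, we place random hypergraphs on the lines of a geometry that has no triangles. Before doing so we replace each point by a large \emph{fiber} of vertices. (Blow-ups also appear in recent lower bounds for $R(K_3,K_t)$ \cite{CJMS,HHKP}.) Each line then needs a triangle-free hypergraph with quadratically many edges, whose edges occur almost independently in a sparse random set. The theorem of Ruzsa and Szemer\'edi \cite{RS} shows that such a hypergraph cannot be linear. We build one from the nearly complete graphs of Alon, Moitra and Sudakov \cite{AMS}, by blowing up exactly two of its $r$ parts.

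The lower bound in Theorem \ref{loose} needs a different construction. For $r\ge4$ the one in \cite{KMV} loses an unbounded factor through Behrend-type sets \cite{Beh}. We avoid such sets by making each fiber a second, much smaller geometry. About half of its directions give edges inside the fibers, and the others give edges between fibers.

For the upper bound in Theorem \ref{loose} we study a random independent set, in the tradition of Shearer \cite{She} and Alon \cite{Alon}. The idea of penalizing pairs that lie in an edge comes from Verstra\"ete and Wilson \cite{VW}, who used it for linear triangle-free hypergraphs. Our new tool is Lemma \ref{hard}, which compares a hard constraint with a soft one. It requires independence only on the parts of a vertex cover of each link, and so it tolerates large codegrees and non-loose triangles.

\subsection{Application to Chromatic Numbers}
\begin{cor}
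Let $r\ge3$. The largest chromatic number of an $n$-vertex $r$-graph is $\Theta((n/\log n)^{1/r})$ among triangle-free $r$-graphs, and $\Theta((n/\log n)^{1/3})$ among $C_3$-free $r$-graphs.
\end{cor}
\begin{proof}
Let $s=r$ in the first case and $s=3$ in the second. By Theorems \ref{all} and \ref{loose}, the least independence number in the class is $\Theta(n^{1-1/s}(\log n)^{1/s})$. The lower bound follows from $\chi\ge n/\alpha$. For the upper bound, removing $O((n/\log n)^{1/s})$ largest independent sets halves the number of vertices. Iterate and sum the resulting series.
\end{proof}

\subsection{Organization}
Section \ref{tools} collects the tools. Theorems \ref{all} and \ref{linear} are proved in Section \ref{secall}. Section \ref{seclower} gives the lower bound in Theorem \ref{loose}, and Section \ref{secupper} gives the upper bound.

\section{Tools}\label{tools}
\subsection{Known Bounds}
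\begin{thm}[Li and Postle \cite{LP}]\label{LP}
For large $\Delta$, every triangle-free $r$-graph of maximum degree at most $\Delta$ has chromatic number $O((\Delta/\log\Delta)^{1/(r-1)})$.
\end{thm}

\begin{thm}[Kostochka, Mubayi and Verstra\"ete \cite{KMV}]\label{KMV}
For $r\ge3$, every $C_3$-free $r$-graph on $s$ vertices has an independent set of size $\Omega(s^{2/3})$.
\end{thm}

\subsection{Probabilistic Inequalities}
A \emph{$p$-random set} contains each vertex independently with probability $p$. We use two standard inequalities from \cite[Chapter 2]{JLR}. Chernoff's bound states that a binomial variable with mean $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$. Janson's inequality states that a $p$-random set is independent in an $r$-graph $G$ with probability at most $\exp(-\mu^2/(2\bar\Delta))$. Here $\mu=|E(G)|p^r$, and $\bar\Delta$ is the sum of $p^{|e\cup f|}$ over ordered pairs of intersecting edges, including $e=f$.

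The next lemma is the usual sampling argument, as in \cite{DLR}.

\begin{lemma}\label{sample}
Let $H$ be a $3$-graph with $n$ vertices and at most $dn$ edges, let $0<\rho\le1$, and let $\mathcal B$ be a family of nonempty vertex sets with $\sum_{B\in\mathcal B}\rho^{|B|}\le\rho n/4$. Then some set $W$ of at least $\rho n/2$ vertices contains no member of $\mathcal B$ and induces maximum degree at most $12\rho^2d$.
\end{lemma}
\begin{proof}
Take a $\rho$-random set. Its expected degree sum is at most $3\rho^3dn$, so on average at most $\rho n/4$ of its vertices have degree above $12\rho^2d$. Delete these, and one vertex from each member of $\mathcal B$ in the set.
\end{proof}

\begin{lemma}\label{hard}
Let $J$ be a random subset of a finite set $V$, and let $S\subseteq V$. Suppose that, given $J\setminus S$, the elements of $S$ belong to $J$ independently, each with probability at most $1/2$. Let $\mathcal F$ be a family of sets that all meet $S$, and let $X$ count the members of $\mathcal F$ contained in $J$. Then every decreasing function $f:2^V\to[0,1]$ satisfies
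\[
\Ex\big[f(J)\I[X=0]\big]\ge\big(\Ex[f(J)e^{-X}]\big)^2.
\]
\end{lemma}
\begin{proof}
By Jensen's inequality we may condition on $J\setminus S$. Write $S=\{y_1,\dots,y_m\}$ and assign each member of $\mathcal F$ to its last element in $S$. Let $X_i$ count the members contained in $J$ that are assigned to one of $y_{i+1},\dots,y_m$. Let $A_i$ and $G_i$ be the conditional expectations of $f(J)\I[X_i=0]$ and $f(J)e^{-X_i}$ given $J\cap\{y_1,\dots,y_i\}$. We show that $A_i\ge G_i^2$ by downward induction; the case $i=0$ is the lemma. For $i=m$ this says $f\ge f^2$.

Assume the inequality for $i$. Fix the states of $y_1,\dots,y_{i-1}$, let $\pi=\Pr[y_i\in J]$, and use superscripts $0$ and $1$ for $y_i\notin J$ and $y_i\in J$. If adding $y_i$ completes no member assigned to $y_i$, then
\[
A_{i-1}=(1-\pi)A_i^0+\pi A_i^1\ge\big((1-\pi)G_i^0+\pi G_i^1\big)^2=G_{i-1}^2.
\]
Otherwise $A_{i-1}=(1-\pi)A_i^0\ge(1-\pi)(G_i^0)^2$. Independence and monotonicity give $G_i^1\le G_i^0$, so in this case $G_{i-1}\le(1-\pi+\pi/e)G_i^0$. Finally, $(1-\pi+\pi/e)^2\le1-\pi$ on $[0,1/2]$, since the left side is convex and the inequality holds at both endpoints.
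\end{proof}

\subsection{Lines in Affine Space}
Let $q$ be prime. A \emph{direction} in $\F_q^m$ is a one-dimensional subspace. A set $\cD$ of directions is a \emph{cap} if any three of them are linearly independent, and a \emph{$\cD$-line} is a translate of a member of $\cD$. The sides of a nondegenerate triangle have distinct, coplanar directions. Hence, for a cap $\cD$,
\begin{equation}\label{cap}
\text{three distinct points that are pairwise joined by $\cD$-lines are collinear.}
\end{equation}
For $f:\F_q^m\to\mathbb R$, write $\overline f$ for the average of $f$, and $f(\ell)$ for its sum over a line $\ell$.

\begin{lemma}\label{var}
Suppose that every hyperplane through the origin contains at most $h$ members of $\cD$. For a uniformly random $\cD$-line $\ell$,
\[
\Ex[f(\ell)]=q\overline f\qquad\text{and}\qquad\Var[f(\ell)]\le\frac{hq^2}{|\cD|}\,\overline{f^2}.
\]
\end{lemma}
\begin{proof}
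Write $f(x)=\sum_\xi\hat f(\xi)e^{2\pi i\xi\cdot x/q}$. The sum of $f$ over the line through $x$ with direction $\delta$ is $q\sum_{\xi\perp\delta}\hat f(\xi)e^{2\pi i\xi\cdot x/q}$. Over a random $x$ this has mean $q\overline f$ and variance $q^2\sum_{0\ne\xi\perp\delta}|\hat f(\xi)|^2$. Average over $\delta\in\cD$ and apply Parseval's identity.
\end{proof}

The directions spanned by $(1,a,a^2)$, $a\in\F_q$, form a cap in $\F_q^3$ with $h=2$. Let $\cL$ be the set of the $q^3$ lines with these directions.

\begin{cor}\label{good}
Let $C\ge16$, and let $f:\F_q^3\to[0,k]$ have sum $Ckq^2$. Then $f(\ell)\ge Ck/2$ for at least $q^3/2$ lines $\ell\in\cL$.
\end{cor}
\begin{proof}
By Lemma \ref{var}, $f(\ell)$ has mean $Ck$ and variance at most $2qk\overline f=2Ck^2$. Apply Chebyshev's inequality.
\end{proof}

\section{Triangle-free Hypergraphs}\label{secall}
The lower bounds in Theorems \ref{all} and \ref{linear} rest on two lemmas. The first turns a hypergraph with many edges into one with small independence number.

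\begin{lemma}[Main Lemma]\label{main}
Let $r\ge3$ and $A=200r(r+3)$. Let $q$ be a sufficiently large prime, let $p=1/(2q)$, and let $k$ be an integer with $A\log q\le k\le q^r$. Suppose $G$ is a triangle-free $r$-partite $r$-graph on at most $kq$ vertices such that
\begin{enumerate}[({G}1)]
\item $|E(G)|p^r\ge Ak(\log q)/q$;
\item $\sum_{f\in E(G):\,f\cap e\ne\emptyset}p^{|f\setminus e|}\le3$ for every edge $e$.
\end{enumerate}
Then there is a triangle-free $r$-graph $H$ on $kq^3$ vertices with $\alpha(H)<8rkq^2$. If $G$ is linear, then so is $H$.
\end{lemma}

\begin{lemma}\label{gadget}
For $r\ge3$ and $\epsilon>0$ there is an integer $M\ge2$ with the following property. For every sufficiently large power $\kappa$ of $M$, there is a linear triangle-free $r$-partite $r$-graph $G_0$ with at least $\kappa^2/2$ edges, whose parts $U_0,\dots,U_{r-1}$ satisfy $|U_0|=|U_1|=\kappa$ and $|U_j|\le\kappa^{1+\epsilon}$ for all $j$.
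\end{lemma}

By linearity, $G_0$ has at most $\kappa^2$ edges and maximum degree at most $\kappa$. We will also use the following fact: in a linear triangle-free hypergraph, if three edges contain respectively the three pairs of a $3$-set, then they are all equal.

\subsection{Proof of Theorems \ref{all} and \ref{linear}}
\noindent\textbf{Upper bounds}.
Let $H$ be a triangle-free $r$-graph on $n$ vertices with $\alpha(H)<t$. Fix a vertex $v$, let $N(v)$ be the set of other vertices that share an edge with $v$, and choose an edge $e_y\supseteq\{v,y\}$ for each $y\in N(v)$. Join $y$ to the vertices of $e_y\setminus\{v,y\}$. This graph on $N(v)$ has average degree at most $2(r-2)$, so there is a set $Y\subseteq N(v)$ with $|Y|\ge|N(v)|/(2r)$ and $e_y\cap Y=\{y\}$ for all $y\in Y$. An edge inside $Y$ containing $y\ne y'$ would form a triangle with $e_y$ and $e_{y'}$. So $Y$ is independent, and $|N(v)|<2rt$.

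Given an edge $e$, let $S\subseteq e$ be a minimal set contained in no other edge. If $S$ had three distinct vertices $u,v,w$, then edges other than $e$ containing $S-u$, $S-v$ and $S-w$ would form a triangle. Thus every edge contains a pair that lies in no other edge, and $|E(H)|\le rnt$. At least half of the vertices therefore have degree at most $2r^2t$. Applying Theorem \ref{LP} to them gives $t=\Omega(n(\log t/t)^{1/(r-1)})$. This proves the upper bound in both theorems.

\medskip
\noindent\textbf{Lower bound in Theorem \ref{all}}.
Take $M$ from Lemma \ref{gadget} with $\epsilon=1/r$. For a large prime $q$, set
\[
k=\lceil2^{r+5}M^2Aq^{r-3}\log q\rceil,
\]
and take $G_0$ with $k/(4M)<\kappa\le k/4$.

Split each vertex of $U_2,\dots,U_{r-1}$ into as few vertices as possible, dividing its edges among them, so that each has degree at most $q^{r-3}$. The resulting $r$-graph $G_1$ is still linear and triangle-free. These $r-2$ parts now have at most $r(\kappa^{1+1/r}+\kappa^2/q^{r-3})=o(kq)$ vertices. Next replace each vertex of $U_0\cup U_1$ by $q$ copies, and each edge by its $q^2$ copies. This gives an $r$-partite $r$-graph $G$ on at most $kq$ vertices.

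Suppose $G$ has a triangle. Its corners lie in three different parts, so by the fact above its three edges are copies of a single edge of $G_1$. One corner lies in a part that was not blown up. That corner belongs to all three edges, a contradiction.

Condition (G1) holds because
\[
|E(G)|p^r\ge\frac{\kappa^2q^2}{2(2q)^r}\ge\frac{k^2q^{2-r}}{2^{r+5}M^2}\ge\frac{Ak\log q}{q}.
\]
For (G2), fix an edge $e$. The copies of the same edge of $G_1$ contribute at most $(1+qp)^2=9/4$. Every other edge meeting $e$ does so in exactly one vertex. There are at most $\kappa q$ such edges through each of the two blown-up vertices of $e$, and at most $q^{r-1}$ through each remaining vertex. They contribute at most
\[
2\kappa qp^{r-1}+(r-2)2^{1-r}\le o(1)+1/4.
\]
So Lemma \ref{main} gives a triangle-free $r$-graph with $\Theta(q^r\log q)$ vertices and independence number $O(q^{r-1}\log q)$. By Bertrand's postulate, we can choose $q=\Theta((t/\log t)^{1/(r-1)})$ so that the independence number is less than $t$. The number of vertices is then $\Theta(tq)$, as required.

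\medskip
\noindent\textbf{Lower bound in Theorem \ref{linear}}.
Fix $0<\eta<1$, and set $\epsilon=\eta/(4r)$ and $k=\lceil q^{r-3+\eta}\rceil$. Take $G=G_0$, where $\kappa$ is the largest power of $M$ with $r\kappa^{1+\epsilon}\le kq$. With constants depending on $\eta$, we have $\kappa^2=\Omega((kq)^{2-2\epsilon})=\Omega(k^2q^{2-\eta/2})$. Hence $|E(G)|p^r=\Omega(kq^{\eta/2-1})$, which gives (G1). The sum in (G2) is at most $1+r\kappa p^{r-1}=1+o(1)$. Lemma \ref{main} now gives a linear triangle-free $r$-graph with $\Theta(q^{r+\eta})$ vertices and independence number $O(q^{r-1+\eta})$. Choose $q$ by Bertrand's postulate and let $\eta$ be arbitrarily small. \qed

\subsection{Proof of Main Lemma}
Add isolated vertices so that $G$ has exactly $kq$ vertices, and call its parts $U_0,\dots,U_{r-1}$. The vertex set of $H$ is $\F_q^3\times[k]$, and the sets $\{x\}\times[k]$ are its fibers. For each $\ell\in\cL$, independently choose a uniformly random bijection $\phi_\ell:\ell\times[k]\to V(G)$. An $r$-subset of $\ell\times[k]$ is an edge of $H$ if its vertices lie in distinct fibers and $\phi_\ell$ maps it to an edge of $G$.

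The corners of a triangle in $H$ would lie over three distinct points, pairwise joined by lines of $\cL$. By \eqref{cap} these points lie on one line $\ell$. All three edges then come from $\ell$, which is impossible since $G$ is triangle-free. Similarly, two edges that share two vertices come from the same line, so $H$ is linear if $G$ is.

Fix a set $I$ of $8rkq^2$ vertices. By Corollary \ref{good}, at least $q^3/2$ lines $\ell\in\cL$ have $|I\cap(\ell\times[k])|\ge4rk$. Consider such a line. Each fiber has $k$ vertices, so we can greedily form $r$ disjoint groups of fibers over $\ell$, each containing between $k$ and $2k$ vertices of $I$. Choose a $k$-subset $I_j$ of $I$ from the $j$th group, for $0\le j<r$. If some edge of $G$ has its vertex in $U_j$ inside $\phi_\ell(I_j)$ for every $j$, then $I$ contains an edge of $H$.

The sets $\phi_\ell(I_j)$ form a uniformly random tuple of disjoint $k$-sets, which we may generate as follows. Independently give each vertex of $G$ the color $j$ with probability $p$, for each $0\le j<r$, and no color with probability $1-rp$. If every color class has size at most $k$, extend the classes at random to disjoint $k$-sets. Otherwise choose a fresh uniformly random tuple. By symmetry the outcome is uniform, and by Chernoff's bound the second case has probability at most $re^{-k/6}$.

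The vertices whose color is the index of their part form a $p$-random set. Put $\mu_0=Ak(\log q)/q$, so that $1/q\le\mu_0\le k$. By (G1), (G2) and Janson's inequality, the probability that $I$ contains no edge from $\ell$ is at most
\[
e^{-\mu_0/6}+re^{-k/6}\le e^{-\mu_0/12}\big(e^{-1/(12q)}+rq^{-A/12}\big)\le e^{-\mu_0/12}.
\]
Different lines are independent, so $I$ is an independent set with probability at most $\exp(-Akq^2(\log q)/24)$. Since $kq^3\le q^{r+3}$, there are at most $\exp(8r(r+3)kq^2\log q)$ choices for $I$. As $A/24>8r(r+3)$, with positive probability none of them is independent. \qed

\subsection{Proof of Lemma \ref{gadget}}
We adapt the geometric construction in \cite{AMS}. Let $B=2^{2r+2}$, choose $M$ with $M^\epsilon\ge2rB$, and let $\kappa=M^D$ with $D\ge2M^4$. For independent uniform points $x,y\in[M]^D$, let $s=\Ex\|y-x\|^2$. Call $u\in\mathbb Z^D$ \emph{typical} if $|\|u\|^2-s|\le D$. The variance of $\|y-x\|^2$ is at most $DM^4$, so by Chebyshev's inequality $y-x$ is typical for at least $\kappa^2/2$ pairs $(x,y)$.

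An integer vector of Euclidean length at most $2r\sqrt D$ has $\ell_1$-norm at most $2rD$. There are at most $2^D\binom{2rD+D}{D}\le B^D$ such vectors. So there is a greedy coloring $c$ of $\mathbb Z^D$, with at most $B^D$ colors, in which distinct points at distance at most $2r\sqrt D$ receive different colors.

For each pair $(x,y)$ with $u=y-x$ typical, form an edge from the vertices
\[
x\in U_0,\qquad y\in U_1,\qquad(x+ju,\,c(u))\in U_j\quad(2\le j<r).
\]
Here $U_0$ and $U_1$ are copies of $[M]^D$, and $|U_j|\le(2rMB)^D\le\kappa^{1+\epsilon}$ for $j\ge2$. Any two vertices of an edge determine $x$ and $u$, so the hypergraph is linear.

Suppose there is a triangle with corners in the parts $U_i,U_j,U_l$, where $i<j<l$. Let $u_1,u_2,u_3$ be the vectors of the edges that join the corners in $(U_i,U_j)$, $(U_j,U_l)$ and $(U_i,U_l)$, respectively. Then $u_3=\theta u_1+(1-\theta)u_2$ with $\theta=(j-i)/(l-i)$, and
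\[
\theta(1-\theta)\|u_1-u_2\|^2=\theta\|u_1\|^2+(1-\theta)\|u_2\|^2-\|u_3\|^2\le2D.
\]
Since $\theta(1-\theta)\ge1/r^2$, we get $\|u_3-u_2\|\le\|u_1-u_2\|\le2r\sqrt D$. As $l\ge2$, the corner in $U_l$ shows that $c(u_2)=c(u_3)$, so $u_2=u_3$. Two edges with the same vector and a common vertex are equal, a contradiction. \qed

\section{A Construction without Loose Triangles}\label{seclower}
We now prove the lower bound in Theorem \ref{loose}. Let $q$ be a large prime. Set $C_0=16r$ and $A_0=25000rC_0^2$, and choose a prime $\sigma$ with $A_0\log q\le\sigma\le2A_0\log q$. We construct a $C_3$-free $r$-graph $H$ on $\F_q^3\times\F_\sigma^4$ with
\begin{equation}\label{goal}
\alpha(H)<32rC_0\sigma^3q^2.
\end{equation}
Thus $H$ has $\Theta(q^3\log^4q)$ vertices and $\alpha(H)=O(q^2\log^3q)$. Choosing a prime $q=\Theta(t^{1/2}/(\log t)^{3/2})$ for which $\alpha(H)<t$ gives the required bound.

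\subsection{The Fibers}
Let $\omega$ be a nonsquare in $\F_\sigma$, and consider the $\sigma^2$ directions spanned by $(1,a,b,a^2-\omega b^2)$, for $a,b\in\F_\sigma$. On every line of the $(a,b)$-plane, $a^2-\omega b^2$ restricts to a quadratic with nonzero leading coefficient. Hence these directions form a cap. A hyperplane contains at most $2\sigma$ of them, because a nonzero polynomial of degree at most two in $a,b$ has at most $2\sigma$ zeros.

Partition the cap into sets $\cD_1$ and $\cD_2$, each of size at least $\sigma^2/3$. There are between $\sigma^5/3$ and $\sigma^5$ lines of each kind. If $J\subseteq\F_\sigma^4$ has size $\gamma\sigma^3$ and $\lambda$ is a random $\cD_i$-line, then Lemma \ref{var} gives
\begin{equation}\label{small}
\Ex|J\cap\lambda|=\gamma,\qquad\Var|J\cap\lambda|\le6\gamma.
\end{equation}

Choose a \emph{center} on every $\cD_2$-line. Let $F$ be the $r$-graph on $\F_\sigma^4$ whose edges are the $r$-subsets of $\cD_2$-lines that contain the center of their line.

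\begin{claim}\label{fiber}
The centers can be chosen so that $\alpha(F)<C_0\sigma^3$.
\end{claim}
\begin{proof}
Choose them independently and uniformly, and let $|J|=C_0\sigma^3$. By \eqref{small} and Chebyshev's inequality, at least half of the $\cD_2$-lines contain $r$ points of $J$. So $J$ is independent with probability at most $(1-1/\sigma)^{\sigma^5/6}\le e^{-\sigma^4/6}$. There are only $e^{O(\sigma^3\log\sigma)}$ choices for $J$.
\end{proof}

\subsection{The Hypergraph}
Fix $F$ as in Claim \ref{fiber}, and put a copy of it on every fiber $\{x\}\times\F_\sigma^4$. Call these edges \emph{fiber edges}.

For each $\ell\in\cL$ and $x\in\ell$, choose a uniformly random shift $\tau_{\ell,x}\in\F_\sigma^4$. For each $\ell\in\cL$ and each $\cD_1$-line $\lambda$, define the \emph{block}
\[
B(\ell,\lambda)=\{(x,\,y+\tau_{\ell,x}):x\in\ell,\ y\in\lambda\}.
\]
We identify it with the grid $\ell\times\lambda$, and choose a uniformly random cell of the grid as its center. All these choices are independent. An $r$-subset of a block is \emph{scattered} if its elements have distinct values of $x$ and distinct values of $y$. The scattered $r$-sets that contain the center of their block are the \emph{cross edges}. Let $H$ consist of the fiber edges and the cross edges.

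\begin{claim}
$H$ has no loose triangle.
\end{claim}
\begin{proof}
Suppose a loose triangle has corners $z_1,z_2,z_3$, lying over the points $x_1,x_2,x_3\in\F_q^3$. The edge joining $z_i$ and $z_j$ is a fiber edge exactly when $x_i=x_j$. If $x_1=x_2=x_3$, then by \eqref{cap} all three edges lie on one $\cD_2$-line of that fiber. They all contain its center, a contradiction.

Otherwise the $x_i$ lie on a common line $\ell\in\cL$, and every cross edge of the triangle comes from $\ell$. (Use \eqref{cap} if the $x_i$ are distinct.) Write $z_i=(x_i,y_i+\tau_{\ell,x_i})$. Each difference $y_i-y_j$ with $i\ne j$ is nonzero. Its direction is in $\cD_2$ if $x_i=x_j$, and in $\cD_1$ otherwise. Since $\cD_1\cup\cD_2$ is a cap, the $y_i$ lie on one line $\lambda$, and so the three directions are equal. All three edges are therefore cross edges of $B(\ell,\lambda)$. They all contain its center, again a contradiction.
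\end{proof}

\subsection{Analysis of the Construction}
Fix a set $I$ of $32rC_0\sigma^3q^2$ vertices. Let $I_x=\{y:(x,y)\in I\}$ and $\gamma_x=|I_x|/\sigma^3$. To prove \eqref{goal}, by Claim \ref{fiber} we need only consider sets with $\gamma_x\le C_0$ for all $x$. By Corollary \ref{good}, at least $q^3/2$ lines $\ell\in\cL$ satisfy
\[
\Gamma:=\sum_{x\in\ell}\gamma_x\ge16rC_0.
\]
Fix such a line. Call a block \emph{ready} if it has a scattered $r$-set inside $I$, and let $Z$ count the ready blocks $B(\ell,\lambda)$. Note that $Z$ depends only on the shifts.

\begin{claim}\label{ready}
$\Ex[Z]\ge\sigma^5/(48C_0)$.
\end{claim}
\begin{proof}
For $\delta\in\cD_1$, let $\pi_x(\delta)$ be the proportion of lines with direction $\delta$ that meet $I_x$. There are $\sigma^3$ such lines, so $\pi_x(\delta)\le\gamma_x$. By \eqref{small} and the Cauchy--Schwarz inequality, the average of $\pi_x(\delta)$ over $\delta\in\cD_1$ is at least $\gamma_x/(\gamma_x+6)\ge\gamma_x/(2C_0)$. So $\pi(\delta)=\sum_{x\in\ell}\pi_x(\delta)$ is at most $\Gamma$ and has average at least $\Gamma/(2C_0)$. It follows that
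\[
\pi(\delta)\ge\Gamma/(4C_0)\ge4r
\]
for at least a proportion $1/(4C_0)$ of the directions in $\cD_1$.

Let $\lambda$ be a line with such a direction $\delta$. The random sets $J_x=\lambda\cap(I_x-\tau_{\ell,x})$, $x\in\ell$, are independent, and $J_x$ is nonempty with probability $\pi_x(\delta)$. By Chebyshev's inequality, at least $r$ of them are nonempty with probability at least $1/2$. Condition on which ones are nonempty, select $r$ of these, and pick a random element of each. The law of $J_x$ is invariant under translation along $\lambda$, so the picked elements are independent and uniform on $\lambda$. They are distinct with probability at least $1-r^2/\sigma\ge1/2$. Thus $B(\ell,\lambda)$ is ready with probability at least $1/4$. Summing over $\lambda$ proves the claim.
\end{proof}

Given the shifts, each ready block contributes an edge inside $I$ with probability at least $1/(q\sigma)$, independently of the others. Since $Z\le\sigma^5\le q\sigma$, the probability that $I$ contains no cross edge from $\ell$ is at most
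\[
\Ex\big[e^{-Z/(q\sigma)}\big]\le1-\frac{\Ex[Z]}{2q\sigma}\le\exp\left(-\frac{\sigma^4}{96C_0q}\right).
\]
Hence $I$ is independent with probability at most $\exp(-\sigma^4q^2/(192C_0))$. As $H$ has at most $q^4$ vertices, there are at most $\exp(128rC_0\sigma^3q^2\log q)$ choices for $I$. Since $\sigma>192\cdot128\,rC_0^2\log q$, the union bound proves \eqref{goal}. \qed

\section{Independent Sets without Loose Triangles}\label{secupper}
We derive the upper bound in Theorem \ref{loose} from a statement about $3$-graphs.

\begin{thm}\label{triple}
For large $d$, every $C_3$-free $3$-graph with $n$ vertices and at most $dn$ edges has an independent set of size $\Omega(n\sqrt{(\log d)/d})$.
\end{thm}

Its proof relies on the following lemma. The \emph{link} of a vertex $v$ is the set of pairs $xy$ such that $vxy$ is an edge, and $d(x,y)$ denotes the number of edges containing $x$ and $y$.

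\begin{lemma}\label{cover}
Let $H$ be a $3$-graph on an $n$-set $V$ with maximum degree at most $\Delta$, where $\Delta$ is large. Suppose that for every vertex $v$ there are sets $S_1,S_2\subseteq V\setminus\{v\}$ such that
\begin{enumerate}[(i)]
\item every pair in the link of $v$ meets $S_1\cup S_2$;
\item no edge avoiding $v$ has two vertices in the same $S_i$.
\end{enumerate}
Then $\alpha(H)\ge\frac{n}{200}\sqrt{(\log\Delta)/\Delta}$.
\end{lemma}

\subsection{Proof of Lemma \ref{cover}}
Let $\beta=\sqrt{(\log\Delta)/\Delta}$. For $J\subseteq V$, let $X_v(J)$ count the pairs of the link of $v$ inside $J$, and let $Y_v(J)=\sum_{y\in J\setminus\{v\}}d(v,y)$. Then
\begin{equation}\label{XY}
X_v(J)\le Y_v(J)\qquad\text{and}\qquad\sum_vY_v(J)\le2\Delta|J|.
\end{equation}
Choose a uniformly random subset $U$ of $V$. Then choose an independent set $I\subseteq V\setminus U$ with probability proportional to the weight
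\[
w(I)=\exp\Big(-\beta\sum_{u\in U}X_u(I)\Big).
\]
Let $p=\Ex|I|/n$. We show that $p>\beta/200$.

The empty set has weight $1$, so the total weight is at least $1$. Therefore the entropy of $I$ given $U$ is at least $\Ex[-\log w(I)]$. By subadditivity and concavity, this entropy is at most $np\log(e/p)$. Hence
\begin{equation}\label{entropy}
\beta\sum_v\Ex\big[\I[v\in U]X_v(I)\big]\le np\log(e/p).
\end{equation}

Fix $v$ and condition on $U'=U\setminus\{v\}$. Let $\nu$ be the distribution on independent sets $J\subseteq V\setminus(U'\cup\{v\})$ proportional to $\exp(-\beta\sum_{u\in U'}X_u(J))$. Let $\nu'$ be the distribution proportional to $e^{-\beta X_v}\nu$, and put
\[
z=\Ex_\nu\big[e^{-\beta Y_v}\I[X_v=0]\big].
\]
If $v\in U$, then $I$ has law $\nu'$. If $v\notin U$, then $v$ can be added to $J$ exactly when $X_v(J)=0$, and adding it multiplies the weight by a factor between $e^{-\beta Y_v(J)}$ and $1$. So in this case $v\in I$ with probability between $z/2$ and $1/2$, and the law of $I$ given $v\notin I$ is $\nu$. Each case has probability $1/2$, so
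\begin{align}
\Pr[v\in I\mid U']&\ge z/4,\label{e1}\\
\Ex[Y_v(I)\mid U']&\ge\tfrac14\big(\Ex_\nu[Y_v]+\Ex_{\nu'}[Y_v]\big),\label{e2}\\
\Ex\big[\I[v\in U]X_v(I)\mid U'\big]&=\tfrac12\Ex_{\nu'}[X_v].\label{e3}
\end{align}

Every constraint and every factor in the definition of $\nu$ comes from an edge avoiding $v$. By (ii), it involves at most one vertex of $S_i$. Thus, once $J\setminus S_i$ is fixed, the weight of $J$ is a constant times a product of numbers in $[0,1]$, one for each vertex of $J\cap S_i$. So $\nu$ satisfies the hypothesis of Lemma \ref{hard} with $S=S_i$.

Write $X_v=X^1+X^2$, where $X^1$ counts the link pairs that meet $S_1$. By (i), the pairs counted by $X^2$ meet $S_2$. Two applications of Lemma \ref{hard} give
\[
z\ge\Big(\Ex_\nu\big[e^{-\beta Y_v-X^1}\I[X^2=0]\big]\Big)^2\ge\Big(\Ex_\nu\big[e^{-\beta Y_v-X_v}\big]\Big)^4.
\]
The last expectation equals $\Ex_\nu[e^{-\beta X_v}]\,\Ex_{\nu'}[e^{-\beta Y_v-(1-\beta)X_v}]$. By Jensen's inequality, \eqref{XY}, \eqref{e2} and \eqref{e3},
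\begin{align*}
-\log z&\le4\big(\beta\Ex_\nu[Y_v]+\beta\Ex_{\nu'}[Y_v]+\Ex_{\nu'}[X_v]\big)\\
&\le16\beta\Ex[Y_v(I)\mid U']+8\Ex\big[\I[v\in U]X_v(I)\mid U'\big].
\end{align*}
Now average over $U'$ and $v$. By \eqref{e1} and Jensen's inequality, the average of the left side is at least $\log(1/(4p))$. Using \eqref{XY} and \eqref{entropy} on the right side, we obtain
\[
\log\frac1{4p}\le32\beta\Delta p+\frac{8p}{\beta}\log\frac ep.
\]
If $p\le\beta/200$, then $\log(1/p)\ge0.4\log\Delta$, and the right side is at most
\[
0.16\log\Delta+0.04\log(e/p)\le0.44\log(1/p)+0.04.
\]
This is a contradiction for large $\Delta$. \qed

\subsection{Proof of Theorem \ref{triple}}
Let $H$ be the $3$-graph. Call a pair \emph{heavy} if it lies in at least four edges of $H$, and \emph{light} otherwise. Let $\mathcal B$ consist of the following sets.
\begin{enumerate}[({B}1)]
\item Pairs $xy$ with $d(x,y)>d^{3/5}$. There are at most $3d^{2/5}n$ of these.
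\item Unions of two distinct edges that share a light pair. These have size four, and there are at most $6dn$ of them.
\item Five-element sets $\{v,x,a,x',a'\}$ such that $vxa$, $xax'$ and $vx'a'$ are edges, $d(x,a)\le d^{3/5}$, and $vx'$ is light. Choosing $(v,x,a)$, then $x'$, then $a'$ shows that there are at most $18d^{8/5}n$ of these.
\end{enumerate}
With $\rho=d^{-9/20}$ we have $\sum_{B\in\mathcal B}\rho^{|B|}=o(\rho n)$. Take $W$ from Lemma \ref{sample}. Then $H[W]$ has maximum degree at most $\Delta=12\rho^2d=12d^{1/10}$. We check the hypotheses of Lemma \ref{cover} in $H[W]$.

Fix $v\in W$, and let $S_1$ be the set of $x\in W$ with $vx$ heavy in $H$. By (B2), the pairs in the link of $v$ in $H[W]$ that miss $S_1$ form a matching. Let $S_2$ contain one end of each. Then (i) holds.

For (ii), let $xx'b$ be an edge of $H[W]$ avoiding $v$. If $x,x'\in S_1$, choose edges $vxa$ and $vx'a'$ of $H$ with $a\notin\{x',b\}$ and $a'\notin\{x,b,a\}$. They form a loose triangle with $xx'b$, which is impossible. If $x,x'\in S_2$, let $xa$ and $x'a'$ be their pairs in the matching. The edges $vxa$, $vx'a'$ and $xx'b$ do not form a loose triangle, so $b\in\{a,a'\}$, say $b=a$. By (B1) we have $d(x,a)\le d^{3/5}$, so $W$ contains a set of type (B3). This is also impossible.

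Lemma \ref{cover} now gives $\alpha(H)\ge\frac{\rho n}{400}\sqrt{(\log\Delta)/\Delta}=\Omega(n\sqrt{(\log d)/d})$. \qed

\subsection{Final Step}
Let $H$ be a $C_3$-free $r$-graph on $n$ vertices with $\alpha(H)<t$, where $t$ is large. We must show that $n=O(t^{3/2}/\sqrt{\log t})$. By passing to an induced subhypergraph we may assume $n\le t^{3/2}$. We reduce to Theorem \ref{triple} by a variant of the sunflower reduction of \cite{KMV}; see also \cite{BDM}.

Call a set $K$ \emph{robust} if, for every set $Z$ of at most $2r$ vertices outside $K$, some edge contains $K$ and avoids $Z$. Every edge is robust. No three robust sets form a loose triangle, since we could extend them to edges one at a time, each time avoiding the other two sets outside the one being extended. In this subsection, a pair is \emph{light} if it is not robust.

Let $\cK$ be the family of minimal sets among the robust sets of size at least three. Every edge contains a member of $\cK$. Put $L=(2r)^r$.

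\begin{claim}
Every light pair lies in at most $L$ members of $\cK$, and $|\cK|\le Ln^2$.
\end{claim}
\begin{proof}
We show by downward induction on $|S|$ that a set $S$ lies in at most $(2r)^{r-|S|}$ members, provided that $|S|\ge3$ or $S$ is a light pair. This is clear if $|S|>r$. If $S$ is robust and $|S|\ge3$, then no member other than $S$ contains it. If $S$ is not robust, there is a set $Z$ of at most $2r$ vertices outside $S$ that meets every edge containing $S$. Then $Z$ meets every robust set containing $S$, and we apply induction to the sets $S+z$ with $z\in Z$.

The robust pairs form a triangle-free graph, so every member contains a light pair. This gives the second statement.
\end{proof}

For each $K\in\cK$, choose an ordered light pair $(v_K,y_K)$ in $K$, and let
\[
T(K)=\{b\in K\setminus\{v_K,y_K\}:v_Kb\text{ is robust and }y_Kb\text{ is light}\}.
\]
The two orders of a light pair give disjoint sets $T(K)$. So we may choose the order such that $T(K)=\emptyset$ if $|K|=3$, and $|T(K)|\le1$ if $|K|=4$.

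\begin{claim}\label{marks}
Let $\mathcal A\subseteq\cK$ be a family with $v_K=v$ for all $K\in\mathcal A$. There is a subfamily $\mathcal A'$ of size at least $|\mathcal A|/(rL)$, whose vertices $y_K$ are distinct, such that $Y=\{y_K:K\in\mathcal A'\}$ has the following property. If an edge of $H$ inside $Y$ contains $y_K$ and $y_{K'}$, for distinct $K,K'\in\mathcal A'$, then $T(K)\cap T(K')\ne\emptyset$.
\end{claim}
\begin{proof}
Choose $\mathcal A'$ greedily so that no two of its members share a light pair containing $v$. Then the $y_K$ are distinct, and $K\cap Y=\{y_K\}$ for all $K\in\mathcal A'$. Let $g\subseteq Y$ be an edge containing $y_K$ and $y_{K'}$. Since $K,K',g$ do not form a loose triangle, $K\cap K'$ contains a vertex $b\ne v$. The pair $vb$ is robust by the choice of $\mathcal A'$, and so $b\notin Y$. If $by_K$ were robust, then $\{b,y_K\}$, $K'$ and $g$ would form a loose triangle. So $b\in T(K)$, and likewise $b\in T(K')$.
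\end{proof}

Apply Claim \ref{marks}, for each $v$, to the members of size three. The set $Y$ is then independent, so $\cK$ has at most $rLnt$ members of size three.

Let $m=t^{1.05}$, and call a pair \emph{crowded} if it lies in more than $m$ members of $\cK$. There are $O(n^2/m)=O(nt^{0.45})$ crowded pairs. Now apply Claim \ref{marks}, for each $v$, to the members of size four that contain no crowded pair. Partition $Y$ according to the value of $T(K)$. The vertices with $T(K)=\emptyset$ lie in no edge inside $Y$. Every other class has at most $m$ vertices, and every edge inside $Y$ lies within one class. By Theorem \ref{KMV}, a class of size $s\le m$ has an independent set of size $\Omega(s/m^{1/3})$. Hence $|Y|=O(tm^{1/3})$, and there are $O(nt^{1.35})$ such members in all.

Let $\mathcal B$ consist of the crowded pairs, the members of size four with no crowded pair, and the members of size at least five. There are $O(n^2)=O(nt^{1.5})$ sets of the last kind. With $\rho=t^{-0.48}$,
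\[
\frac1{\rho n}\sum_{B\in\mathcal B}\rho^{|B|}=O\big(t^{0.45-0.48}+t^{1.35-1.44}+t^{1.5-1.92}\big)=o(1).
\]
Apply Lemma \ref{sample} to $\mathcal B$ and the members of size three. We obtain a set $W$ with $|W|\ge\rho n/2$ inside which every member of $\cK$ is a triple. These triples form a $C_3$-free $3$-graph of maximum degree at most $d=12rL\rho^2t=12rLt^{0.04}$, and its independent sets are independent in $H$. By Theorem \ref{triple},
\[
t>\alpha(H)=\Omega\left(\rho n\sqrt{\frac{\log d}{d}}\right)=\Omega\left(n\sqrt{\frac{\log t}{t}}\right).
\]
This completes the proof of Theorem \ref{loose}. \qed

\end{document}
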